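\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\newtheorem*{corn}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{remi}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fe}{\mathfrak{e}}
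\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Prism}{\boldsymbol{\Delta}}
\newcommand{\Ainf}{\mathrm{A}_{\mathrm{inf}}}
\newcommand{\BdR}{\mathrm{B}_{\mathrm{dR}}}
\newcommand{\Bmax}{\mathrm{B}_{\mathrm{max}}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\Sht}{\mathbf{Sht}}
\newcommand{\Loc}{\mathbf{Loc}}
\newcommand{\BKF}{\mathbf{BKF}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\sht}{\mathrm{sht}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\txi}{\tilde{\xi}}
\newcommand{\isomto}{\xrightarrow{\sim}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
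\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\red}{red}

\title{Shtukas are geometrically prismatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $p$-adic shtukas on a smooth formal scheme $\X$ over the ring of integers of a discretely valued $p$-adic field $K$. Every such shtuka becomes a prismatic $F$-crystal over $\cO_C$, where $C$ is a completed algebraic closure of $K$. This identifies shtukas with the Galois-equivariant prismatic $F$-crystals on $\X_{\cO_C}$ whose special fiber is unramified. Over $\cO_C$, we show that a shtuka is prismatic exactly when its de Rham $v$-bundle is analytic. We also identify de Rham shtukas with log prismatic $F$-crystals, and show that a crystalline local system comes from a shtuka if and only if it has prismatically good reduction. All the equivalences are bi-exact, and so hold with $\cG$-structure.
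\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Integral $p$-adic Hodge theory has two candidates for the notion of a family of $\Z_p$-motives over a $p$-adic formal scheme $\X$. One is the category $\Vect^\varphi(\X_{\Prism})$ of \emph{prismatic $F$-crystals} of Bhatt and Scholze \cite{BS23}. These carry infinitesimal information: they have a connection, a crystalline realization, and a cohomology theory. The other is the category $\Sht(\X)$ of \emph{shtukas} on the $v$-sheaf $\X^\lozenge$ (see \cite{SW} and \cite{PR}), in terms of which Pappas and Rapoport characterize integral models of Shimura varieties. A shtuka can only be evaluated on perfectoid objects, and so has no visible infinitesimal structure.

The two notions are related by the shtuka realization functor
\[
T_\sht\colon \Vect^\varphi(\X_{\Prism})\to\Sht(\X)
\]
of \cite[\S4.4]{PR} and \cite[\S3]{Dan}, whose Tannakian properties were studied by Imai, Kato and Youcis in \cite[\S3]{IKY}. This paper determines what else lies in the target. Fix a complete discretely valued extension $K$ of $\Q_p$ with perfect residue field $k$, absolute Galois group $\Gamma_K$, and completed algebraic closure $C$.

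\begin{thmi}[see Theorem \ref{thm:arith}]\label{thmi:main}
Let $\X$ be a smooth formal $\cO_K$-scheme. The pullback to $\X_{\cO_C}$ of any shtuka on $\X$ is the realization of a unique prismatic $F$-crystal. This gives a bi-exact $\otimes$-equivalence
\[
\Sht(\X)\isomto\Vect^\varphi\big((\X_{\cO_C})_{\Prism}\big)^{\Gamma_K,\mathrm{ur}}.
\]
Here the target consists of the prismatic $F$-crystals with a continuous $\Gamma_K$-action for which inertia acts trivially on the special fiber.
\end{thmi}

No condition is placed on the local system underlying the shtuka, and this local system need not be de Rham (see Example \ref{ex:arith}). Nevertheless, every shtuka on $\X$ has a Gauss--Manin connection over $\cO_C$ and an $\Ainf$-cohomology theory. Moreover its special fiber, a priori an $F$-crystal on the perfection of $\X_k$, descends to $\X_k$ (see Corollary \ref{cor:real}).

We now describe the geometric result behind Theorem \ref{thmi:main}, and then say which shtukas are prismatic already over $\cO_K$.

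\para{Shtukas over $\cO_C$} A shtuka $\cP$ has a de Rham specialization $\cP_\dR$, which is a vector bundle on the $v$-site of the generic fiber $\X_\eta$. Call a $v$-bundle \emph{analytic} if it comes from a vector bundle for the analytic topology. In the next statement $C$ may be any complete algebraically closed extension of $\Q_p$.

\begin{thmi}[see Theorem \ref{thm:geom}]\label{thmi:geom}
Let $\X$ be a connected smooth formal $\cO_C$-scheme. Then $T_\sht$ is fully faithful, and the following conditions on a shtuka $\cP$ are equivalent:
\begin{enumerate}
\item $\cP$ comes from a prismatic $F$-crystal;
\item $\cP_\dR$ is analytic;
\item $\cP_\dR$ is analytic on some non-empty open subset of $\X_\eta$.
\end{enumerate}
They hold whenever $\cP$ is isoclinic at one closed point of the special fiber.
\end{thmi}

These conditions can fail (see Example \ref{ex:geom}). Morrow and Tsuji \cite{MT} describe prismatic $F$-crystals over $\cO_C$ by means of a smallness hypothesis, which asks that a Galois action be trivial modulo $\mu=[\varepsilon]-1$, integrally and on all of $\X$. For shtukas, Theorem \ref{thmi:geom} replaces this by a rational condition at a single zero of $\mu$, on an arbitrarily small disc.

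\para{De Rham shtukas} The $v$-sheaf $\X^\lozenge$ does not distinguish $\X$ from $\X$ with its standard log structure $M_\X$. For de Rham shtukas this is the only discrepancy.

\begin{thmi}[see Proposition \ref{prop:ff} and Theorem \ref{thm:dR}]\label{thmi:dR}
Let $\X$ be a connected semistable formal $\cO_K$-scheme.
\begin{enumerate}
\item The \'etale realization $T_\et\colon\Sht(\X)\to\Loc_{\Z_p}(\X_\eta)$ is fully faithful.
\item The functor $T_\sht$ is a bi-exact equivalence from $\Vect^\varphi((\X,M_\X)_{\Prism})$ to the category of shtukas which are de Rham at one classical point.
\item If $\X$ is smooth, then $T_\sht$ is a bi-exact equivalence from $\Vect^\varphi(\X_{\Prism})$ to the category of shtukas which are crystalline at one classical point.
\end{enumerate}
\end{thmi}

By bi-exactness, these equivalences pass to $\cG$-objects for any smooth affine group $\Z_p$-scheme $\cG$ with connected fibers. In the situation typical of Shimura varieties, no hypothesis on the generic fiber is needed.

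\begin{corn}[see Corollary \ref{cor:G}]
Suppose that $\cG_{\Q_p}$ is reductive, and that $\X$ is connected and smooth over $\cO_K$ or $\cO_C$. A $\cG$-shtuka on $\X$ which is basic at one closed point comes from a unique $\cG$-object in prismatic $F$-crystals.
\end{corn}

\begin{remi}\label{remi:IKY}
A crystalline $\Z_p$-local system is said in \cite{IKY} to have \emph{prismatically good reduction} if its analytic prismatic $F$-crystal is locally free. By Theorem \ref{thmi:dR}, this happens exactly when it comes from a shtuka. Not every crystalline local system has this property (see \cite[Example 3.36]{DLMS1}). So the functor of \cite[Theorem 3]{IKY}, stated there for all \emph{analytic} prismatic $F$-crystals, must be restricted to prismatic $F$-crystals. The construction in \cite[\S3.3.2]{IKY} uses a map $\mathcal{Y}_{[0,\infty)}(S)\to\Spec(W(R^+))-V(p,\xi)$, which does not exist when the untilt has characteristic $p$. The construction for prismatic $F$-crystals is unaffected.
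\end{remi}

\para{The method of proof} The \'etale $\varphi$-module of a shtuka always descends from a perfectoid toric cover, and so carries normalized trace operators. We first show that the shtuka is small if and only if these traces satisfy an integrality condition. This condition can be tested on the formal polydisc around a single point.

On that polydisc, the shtuka becomes constant over a crystalline period ring, up to a unipotent Galois cocycle. We trivialize the cocycle one monomial at a time. The only obstruction is a Higgs field, and over $\cO_K$ it vanishes by Tate's theorem. The trivialization provides a second family of traces. We show that these have no poles, bound them using Frobenius, and then prove that they agree with the \'etale traces.

\para{Relation to earlier work} We use G\"uthge's description of shtukas as $F$-crystals on the perfect prismatic site \cite{Gut}, and the equivalences of \cite{MT}. Normalized traces go back to Tate \cite{Tate}. The idea of spreading a lattice along the Frobenius translates of a divisor, and then proving boundedness, comes from \cite{Kis} and \cite{BS23}, where boundedness is obtained by other means.

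Over $\Spf(\cO_K)$, the full faithfulness of $T_\sht$ is due to Daniels \cite{Dan}, and the de Rham case is closely related to Du's work \cite{Du}. Part (1) of Theorem \ref{thmi:dR} should be compared with \cite[Theorem 2.7.7]{PR}, which concerns restriction to shtukas on the generic fiber. Parts (2) and (3) rely on the results of \cite{LZ}, \cite{GY}, \cite{GR}, \cite{DLMS2} and \cite{MW}, while Theorems \ref{thmi:main} and \ref{thmi:geom} do not. We do not treat singularities worse than semistable ones.

\para{Notation and conventions}
\begin{itemize}
\item Formal schemes are $p$-adic. Semistable formal schemes and their log structures are as in \cite{DLMS2}.
\item We write $I_K\subseteq\Gamma_K$ for the inertia group, $\chi$ for the cyclotomic character, and $\varpi$ for a uniformizer of $K$.
\item We write $\kappa$ for the residue field of $C$ and fix a section $\kappa\to\cO_C^\flat$, the canonical one if $C$ is attached to $K$. The valuation $v$ of $C^\flat$ satisfies $v(p^\flat)=1$.
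\item In $\Ainf=W(\cO_C^\flat)$ we set $q=[\varepsilon]$, $\mu=q-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $\txi=\varphi(\xi)$.
\item For a perfectoid ring $S$ we set $\overline{S}=(S/p)_{\mathrm{red}}$. Its prism is normalized to be $(\Ainf(S),\ker(\theta\circ\varphi^{-1}))$.
\item An equivalence is \emph{bi-exact} if it and its quasi-inverse are exact.
\end{itemize}

\section{Shtukas and generalized representations}\label{s:prelim}

In this section we describe shtukas in coordinates, and reduce the property of being prismatic to an integrality condition.

\subsection{The perfect prismatic site}\label{ss:perf}
For a perfectoid ring $S$ with prism $(\Ainf(S),I)$, let $\BKF(S)$ be the category of finite projective $\Ainf(S)$-modules $M$ with an isomorphism $\varphi_M\colon\varphi^*M[1/I]\isomto M[1/I]$. By \cite[\S5]{Gut} there is a bi-exact $\otimes$-equivalence
\[
\Sht(\X)\simeq\lim_{\Spf(S)\to\X}\BKF(S),
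\]
where $S$ runs over perfectoid rings. We write $\cP(S)$ for the value of $\cP$ at $S$.

In these terms $T_\sht$ is restriction to perfect prisms. The local system $T_\et(\cP)$ corresponds to the \'etale $\varphi$-modules $\cP(S)[1/I]^\wedge_p$, and $\cP_\dR$ is given by $\cP(S)\otimes_{\Ainf(S),\theta}S[1/p]$. Shtukas satisfy $v$-descent (see \cite[Proposition 19.5.3]{SW}).

The functor $T_\sht$ reflects exactness of short complexes. Indeed, exactness over a prism $(A,I)$ can be checked at the residue fields $k'$ of the maximal ideals of $A$. Each map $A\to k'$ gives a map from $(A,I)$ to the perfect prism $(W(k'_{\mathrm{perf}}),(p))$.

A perfectoid ring $S$ is reduced, and if it is $p$-torsion-free then it is closed under $p$-th roots in $S[1/p]$ (see \cite[\S2.1]{CS}). This has the following two consequences.
\begin{enumerate}
\item[(P1)] The ideal $S[p^\infty]$ injects into $\overline{S}$.
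\item[(P2)] If $S$ is $p$-torsion-free, then $\ker(S\to\overline{S})$ is the set of all topologically nilpotent elements of $S[1/p]$.
\end{enumerate}

\subsection{Descent along toric covers}

\begin{nota}\label{nota:chart}
Let $\cO$ be $\cO_K$ or $\cO_C$.
\begin{itemize}
\item A \emph{chart} is a $p$-completely \'etale $\cO\langle t_1,\dots,t_d\rangle$-algebra $R$ with $\Spf(R)$ connected. It is \emph{toric} if the $t_i$ are units.
\item We set $R_\infty=R\widehat{\otimes}_{\cO\langle t\rangle}\cO_C\langle t^{1/p^\infty}\rangle$ and $A_\infty=\Ainf(R_\infty)$. We also write $t^a$ for the element $[t^\flat]^a$ of $A_\infty$.
\item The group $\Gamma=\Z_p^d$, with basis $\gamma_1,\dots,\gamma_d$, acts by $\gamma(t^a)=q^{\langle a,\gamma\rangle}t^a$.
\item If $\cO=\cO_K$ we set $\Pi=\Gamma\rtimes\Gamma_K$ and $\Pi_0=\Gamma\rtimes I_K$. If $\cO=\cO_C$ we set $\Pi=\Pi_0=\Gamma$.
\end{itemize}
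\end{nota}

\begin{prop}\label{prop:descent}
For a shtuka $\cP$ on a chart $R$, the object $M=\cP(R_\infty)$ of $\BKF(R_\infty)$ has a continuous semilinear $\Pi$-action, and $\Pi_0$ acts trivially on $M\otimes W(\overline{R}_\infty)$. If $R$ is toric, this defines a bi-exact equivalence from $\Sht(\Spf(R))$ to the category of such objects.
\end{prop}

\begin{proof}
The first claim follows by functoriality, with continuity obtained by evaluating $\cP$ on the ring of continuous functions $C^0(\Pi,R_\infty)$.

Suppose that $R$ is toric. As $R_\infty$ is the completion of a faithfully flat integral $R$-algebra, $\Spd(R_\infty)\to\Spd(R)$ is a $v$-cover. Its \v{C}ech nerve is $\Spd(S_\bullet)$, where $S_j$ is the perfectoidization of the $(j+1)$-fold completed tensor power of $R_\infty$ over $R$ (see \cite[Theorem 10.11]{BS22}).

The natural map $S_1\to C^0(\Pi,R_\infty)$ is an isomorphism after inverting $p$, because the generic fiber of the cover is a $\Pi$-torsor. On reductions it is the inclusion
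\[
\overline{S}_1=C^0(\Pi/\Pi_0,\overline{R}_\infty)\subseteq C^0(\Pi,\overline{R}_\infty).
\]
So $S_1$ is $p$-torsion-free by (P1), and by (P2) it is the preimage of $\overline{S}_1$ in $C^0(\Pi,R_\infty)$. Therefore
\[
\Ainf(S_1)=C^0(\Pi,A_\infty)\times_{C^0(\Pi,W(\overline{R}_\infty))}C^0(\Pi/\Pi_0,W(\overline{R}_\infty)).
\]
An isomorphism between the two pullbacks of $M$ to $S_1$ is thus a continuous family of semilinear automorphisms, indexed by $\Pi$, whose reductions depend only on the class in $\Pi/\Pi_0$. Likewise $S_2$ embeds in $C^0(\Pi^2,R_\infty)$, so the cocycle condition says that this family is an action. Finally, exactness can be checked on $R_\infty$, since it can be checked at geometric points of the special fiber.
\end{proof}

\subsection{A criterion to be a prismatic $F$-crystal}\label{ss:criterion}
Let $R$ be a chart over $\cO_C$. Let $A$ be the $(p,\xi)$-completely \'etale $\Ainf\langle t\rangle$-algebra lifting $R$ along $\theta$. This is a subring of $A_\infty$ stable under $\varphi$ and $\Gamma$, and $\Gamma$ acts trivially on $A/\mu$. We have
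\[
A_\infty=\widehat{\bigoplus}_{a\in(\Z[1/p]\cap[0,1))^d}A\,t^a.
\]
For $\alpha\in(\Z[1/p]/\Z)^d$, let $\pr_\alpha$ be the projection to the summand with $a\in\alpha$. Let $\cP$ be a shtuka on $R$, and set $M=\cP(R_\infty)$.

\begin{defn}
We call $M$ \emph{small} if $M=N\otimes_AA_\infty$ for a $\Gamma$-stable finite projective $A$-submodule $N$ such that $\varphi_M(\varphi^*N)[1/\txi]=N[1/\txi]$ and $\Gamma$ acts trivially on $N/\mu$.
\end{defn}

\begin{thm}[{Morrow--Tsuji, \cite[\S\S1--3]{MT}}]\label{thm:MT}
If $R$ is toric, then evaluation on $(A_\infty,(\txi))$ is an equivalence from $\Vect^\varphi(R_{\Prism})$ to the category of small objects of $\BKF(R_\infty)$ with continuous semilinear $\Gamma$-action.
\end{thm}

Together with Proposition \ref{prop:descent}, this shows that on a toric chart $T_\sht$ is fully faithful, and that its essential image consists of those $\cP$ for which $M$ is small.

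Write $(-)^\et$ for the operation of inverting $[p^\flat]$ and $p$-completing, so that $A_\infty^\et=W(R_\infty^\flat[1/p^\flat])$. The ring $A_\infty^\et/p$ is the completed perfection of $A^\et/p$. Base change is therefore an equivalence on \'etale $\varphi$-modules (see \cite[\S3]{BS23}). So we may write uniquely
\[
M^\et=N^\et\otimes_{A^\et}A_\infty^\et
\]
for an \'etale $\varphi$-module $N^\et$ over $A^\et$, and $N^\et$ is $\Gamma$-stable. Define the \emph{\'etale traces} on $M^\et$ by $\pi_\alpha=1\otimes\pr_\alpha$.

\begin{lem}\label{lem:criterion}
The module $M$ is small if and only if
\begin{equation}\label{eq:star}
\pi_\alpha(M)\subseteq M\quad\text{and}\quad(\gamma-1)\pi_0(M)\subseteq\mu M\qquad\text{for all }\alpha\text{ and }\gamma.
\end{equation}
\end{lem}

\begin{proof}
If $M$ is small then $N^\et=N\otimes_AA^\et$, and \eqref{eq:star} is clear. Conversely, assume \eqref{eq:star} and set $N=\pi_0(M)=M\cap N^\et$.

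For $x\in M$ write $\pi_\alpha(x)=t^ax_a$ with $x_a\in N^\et$. As $t^a$ is a non-zero-divisor in $R_\infty^\flat/p^\flat$, Teichm\"uller expansions show that $x_a\in M$, so that $x_a\in N$. The sum $x=\sum t^ax_a$ converges $(p,\xi)$-adically. By Nakayama's lemma, finitely many elements of $N$ generate $M$.

The resulting surjection $A_\infty^r\to M$ intertwines $\pr_0$ and $\pi_0$. If $\sigma$ is an $A_\infty$-linear section, then $\pr_0\circ\,\sigma|_N$ is a section of $A^r\to N$. Thus $N$ is finite projective. The surjection $N\otimes_AA_\infty\to M$ respects the projectors and is injective on each $N\otimes t^a$, so it is an isomorphism.

Finally, $\txi^{-h}M\cap N^\et=\txi^{-h}N$ for all $h$, and $\mu M\cap N^\et=\mu N$. The second equality shows that $\Gamma$ acts trivially on $N/\mu$. The first shows that $\varphi_M$ induces a map $\varphi^*N[1/\txi]\to N[1/\txi]$. This map is a direct summand of $\varphi_M$, and so is bijective.
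\end{proof}

By pairing with elements of $M^\vee$, we can view \eqref{eq:star} as saying that certain elements of $A_\infty^\et$ lie in $A_\infty$. Looking again at Teichm\"uller expansions gives the following principle.
\begin{enumerate}
\item[(I)] Let $R_\infty^\flat\to R'$ be a map to a $p^\flat$-torsion-free perfect ring which is injective modulo $p^\flat$. An element of $A_\infty^\et$ lies in $A_\infty$ as soon as its image in $W(R'[1/p^\flat])$ lies in $W(R')$.
\end{enumerate}
Note that $R/p\simeq R_\kappa\otimes_\kappa\cO_C/p$ by the uniqueness of \'etale lifts, and that $R_\kappa$ is a domain. So (I) applies to restriction to a non-empty affine open subset. As smallness is clearly preserved by such a restriction, we obtain the following.

\begin{cor}\label{cor:open}
Let $\Spf(R')\subseteq\Spf(R)$ be a non-empty affine open subset, with the induced coordinates. Then $\cP(R_\infty)$ is small if and only if $\cP(R'_\infty)$ is small.
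\end{cor}

\section{Shtukas on a formal polydisc}\label{s:local}

In this section we verify \eqref{eq:star} by completing at a point.

\begin{nota}\label{nota:local}
Fix the following data.
\begin{itemize}
\item $R$ is a chart over $\cO_C$ with an $\cO_C$-point $x$ at which all the $t_i$ vanish.
\item $\cP$ is a shtuka on $R$, and $M=\cP(R_\infty)$ has rank $n$.
\item $\sA$ is the $(p,[p^\flat],t)$-adic completion of $\Ainf[t^{1/p^\infty}]$. It is a local ring, and is the ring of Witt vectors of the perfect ring $\sA/p$.
\item $A_\infty\to\sA$ is the map given by expansion at $x$, and $\sM=M\otimes_{A_\infty}\sA$.
\item $\red\colon\sA\to W(\kappa)$ is the reduction map, and $D=\sM\otimes_{\red}W(\kappa)[1/p]$ is the isocrystal of $\cP$ at the closed point of $x$.
\end{itemize}
\end{nota}

\begin{thm}\label{thm:local}
The module $M$ is small in each of the following cases:
\begin{enumerate}
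\item[(a)] $\cP_\dR$ is analytic on a neighborhood of $x$;
\item[(b)] $(R,t,x,\cP)$ is obtained by base change from $\cO_K$, with $k$ algebraically closed;
\item[(c)] $D$ is isoclinic.
\end{enumerate}
\end{thm}

\subsection{Period rings}
For a real number $s>0$, let $B_s$ be the completion of $\Ainf[1/p]$ for the multiplicative valuation
\[
v_s\Big(\sum p^j[x_j]\Big)=\inf_j\big(j+s\,v(x_j)\big).
\]
Set $B^+=\bigcap_sB_s$. We use the following standard facts (see \cite[Chapters 1--2]{FF}, in particular \S1.10).
\begin{enumerate}
\item[(B1)] For $s\leqslant s'$ we have $B_s\subseteq B_{s'}$ and $v_s\leqslant v_{s'}$. Frobenius is an isometry $B_{ps}\isomto B_s$. Each $v_s$ induces the $(p,\xi)$-adic topology on $\Ainf$.
\item[(B2)] An element $f\in B^+$ with $v_s(f)\geqslant0$ for all $s$ lies in $\Ainf$.
\item[(B3)] For $l\in\Z$ we have $v_s(\varphi^l\xi)=\min(1,p^ls)$. If $s>p^{-l}$ then $\varphi^l\xi$ is a unit in $B_s$. Otherwise $\theta\varphi^{-l}$ induces an isomorphism $B_s/\varphi^l\xi\isomto C$.
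\item[(B4)] If $f\in B^+$ (resp.\ $f\in\Ainf$) satisfies $\theta(\varphi^jf)=0$ for all $j\geqslant0$, then $f\in\mu B^+$ (resp.\ $f\in\mu\Ainf$).
\end{enumerate}
Since $\varphi^l\mu=\varphi^l(\xi)\varphi^{l-1}(\mu)$, (B3) gives
\begin{equation}\label{eq:mu}
v_s(\varphi^l\mu)\leqslant v_s(\mu)+\max(l,0).
\end{equation}
For $\Ainf$, (B4) is \cite[5.1.3]{Fon}. For $B^+$, the hypothesis says that $f$ vanishes on the divisor of $\mu$, so $f/\mu$ lies in the Fargues--Fontaine ring $B$. The subring $B^+\subseteq B$ is defined by the condition $\lim_{s\to\infty}v_s/s\geqslant0$, and by \eqref{eq:mu} this limit is $0$ for $\mu$.

For $a\in\N[1/p]^d$ set $|a|=\sum a_i$. Define
\[
\sB_s=\Big\{f=\sum_{a\in\N[1/p]^d}f_at^a:\ f_a\in B_s,\ v_s(f_a)+s|a|\to\infty\Big\},\qquad \sB=\bigcap_s\sB_s,
\]
and put $v_s(f)=\min_a(v_s(f_a)+s|a|)$. Limits over $a$ are taken along the cofinite filter. The ring $\sA$ consists of the elements of $\sB_s$, for any $s$, with all $f_a\in\Ainf$. Frobenius is an isometry $\sB_{ps}\isomto\sB_s$, the group $\Gamma$ acts continuously by isometries, and $\red$ extends to $\sB_s\to W(\kappa)[1/p]$.

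Applying (B1) and (B2) to each coefficient shows that, for $c\in\Z$,
\begin{equation}\label{eq:bounded}
f\in\sB\ \text{ and }\ v_s(f)\geqslant-c\text{ for arbitrarily small }s\quad\Longrightarrow\quad f\in p^{-c}\sA.
\end{equation}
We set $\pr_\alpha(f)=\sum_{a\in\alpha}f_at^a$. This is compatible with the projector $\pr_\alpha$ on $A_\infty$.

\subsection{Trivializing Frobenius}
For $d=0$ the following lemma is due to Fargues and Fontaine (cf.\ \cite[Lemma 4.27]{BMS}).

\begin{lem}\label{lem:rigid}
There is a $\varphi$-equivariant isomorphism $\iota\colon D\otimes\sB_1\isomto\sM\otimes_\sA\sB_1$ whose reduction is the identity of $D$.
\end{lem}

\begin{proof}
Let $F$ be the matrix of $\varphi_M$ in a basis of $\sM$, and set $b=\red(F)$. We seek $X\in\GL_n(\sB_1)$ with
\begin{equation}\label{eq:X}
F\varphi(X)=Xb,\qquad\red(X)=1.
\end{equation}
The element $\omega=\log(q)/\mu=\prod_{j\geqslant0}\varphi^j(\txi)/p$ is a unit of $B_1$, and $\txi\varphi(\omega)=p\omega$. So \eqref{eq:X} is unchanged by the substitution
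\begin{equation}\label{eq:twist}
(F,b,X)\mapsto(\txi F,\,pb,\,\omega X).
\end{equation}
We may therefore assume that $F$ and $\txi^hF^{-1}$ have entries in $\sA$, for some $h\geqslant 1$.

Let $\mathfrak{n}=\ker(\red)$, and let $\mathfrak{a}\subseteq\mathfrak{n}$ be the ideal generated by all $[p^\flat]^{1/p^j}$ and $t_i^{1/p^j}$. For every $r$ we have $\mathfrak{n}=\mathfrak{a}+p^r\mathfrak{n}$. Frobenius is bijective on $\mathfrak{n}$, and is topologically nilpotent on it for the $(p,[p^\flat],t)$-adic topology.

Let $\Phi(Y)=b\varphi(Y)b^{-1}$. The operator $1-\Phi$ on $\Mat_n(\mathfrak{n}[1/p])$ has a $\Q_p$-linear right inverse $\Psi$ which is bounded for the $p$-adic norm. To see this, decompose $\End(D)$ by slopes. On the parts of slope $\geqslant0$ take $\Psi=\sum_{j\geqslant0}\Phi^j$, which in slope $0$ converges by topological nilpotence. On the parts of slope $<0$ take $\Psi=-\sum_{j\geqslant1}\Phi^{-j}$.

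Now write $F\equiv b+p^rZ$ modulo $\mathfrak{a}$, with $Z\in\Mat_n(\mathfrak{n})$. For $r$ large, the map
\[
Y\mapsto\Psi\big(p^rZ\varphi(1+Y)b^{-1}\big)
\]
is a $p$-adic contraction of $p\Mat_n(\mathfrak{n})$. Its fixed point satisfies $(b+p^rZ)\varphi(1+Y)=(1+Y)b$. After changing basis by $1+Y$, we may thus assume that $F\equiv b$ modulo $\mathfrak{a}$.

We conclude with Dwork's trick. Set $F_m=F\varphi(F)\cdots\varphi^{m-1}(F)$, and define $b_m$ likewise. Then
\[
F_{m+1}b_{m+1}^{-1}-F_mb_m^{-1}=F_m\,\varphi^m(F-b)\,b_{m+1}^{-1}.
\]
The right-hand side has $v_1\geqslant\epsilon p^m-h(m+1)$ for a fixed $\epsilon>0$. As $v_1(\varphi^j\txi)=1$ for $j\geqslant0$, the same estimate holds for the inverses $b_mF_m^{-1}$. So $X=\lim F_mb_m^{-1}$ exists in $\GL_n(\sB_1)$, and it satisfies \eqref{eq:X}.
\end{proof}

Write $\End(D)=\bigoplus_\lambda\fe_\lambda$ for the slope decomposition, so that $\fe_\lambda\fe_{\lambda'}\subseteq\fe_{\lambda+\lambda'}$.

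\begin{lem}\label{lem:aut}
The group of $\varphi$-equivariant automorphisms of $D\otimes\sB_1$ with trivial reduction is
\[
\cU=1+\bigoplus_{\lambda<0}(\fe_\lambda\otimes\sB)^{\varphi=1}.
\]
\end{lem}

\begin{proof}
In a suitable basis of $\fe_\lambda$, the coordinates $f$ of an element of $(\fe_\lambda\otimes\sB_1)^{\varphi=1}$ satisfy $f=p^{r\lambda}\varphi^r(f)$ for some $r\geqslant1$. Thus $f\in\sB$ and $v_s(f)=r\lambda+v_{p^rs}(f)$. If $\lambda>0$, this forces $f=0$. If $\lambda=0$, then by \eqref{eq:bounded} the element $f$ lies in $\sA[1/p]^{\varphi^r=1}=W(\mathbb{F}_{p^r})[1/p]$, and so is determined by $\red(f)$. If $\lambda<0$, then $\red(f)=0$.
\end{proof}

\subsection{Trivializing the $\Gamma$-action}
The hypotheses of Theorem \ref{thm:local} enter only through the next result.

\begin{prop}\label{prop:equivariant}
In each of the cases \textup{(a)}, \textup{(b)} and \textup{(c)}, the isomorphism $\iota$ can be chosen to be $\Gamma$-equivariant, with $\Gamma$ acting trivially on $D$.
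\end{prop}

\begin{proof}
Write $\iota^{-1}\gamma\iota=c(\gamma)\circ(1\otimes\gamma)$. The point $R_\infty\to\cO_C$ above $x$ is fixed by $\Gamma$, so $c(\gamma)$ specializes to $1$ at $t=0$. In particular, $c$ is a continuous cocycle with values in $\cU$. In case (c) we have $\cU=1$, and there is nothing to prove.

In general, suppose that $c-1$ involves only slopes $\leqslant\lambda$, where $\lambda<0$. Its component $z$ of slope $\lambda$ is an additive cocycle with values in $(\fe_\lambda\otimes\sB)^{\varphi=1}$. It suffices to find $y$ in this group with $z(\gamma)=\gamma(y)-y$. Indeed, replacing $\iota$ by $\iota\circ(1-y)$ then removes the slope $\lambda$, and there are only finitely many slopes.

Write $z(\gamma)=\sum_az_a(\gamma)t^a$. We have $z_0=0$ and $z_{pa}=\varphi(z_a)$. As $\Gamma$ is commutative, we also have
\begin{equation}\label{eq:cocycle}
(q^{\langle a,\gamma'\rangle}-1)z_a(\gamma)=(q^{\langle a,\gamma\rangle}-1)z_a(\gamma').
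\end{equation}

\medskip
\noindent\textbf{Claim:} $\theta(z_a(\gamma))=0$ in $\fe_\lambda\otimes C$ for all $a\in\N^d$.
\medskip

In case (b), the cocycle $c$ extends to $\Gamma\rtimes\Gamma_K$. It still takes values in $\cU$, because $\Gamma_K=I_K$ acts trivially on $D$. For $\sigma\in\Gamma_K$ set $\gamma'=\sigma\gamma\sigma^{-1}=\chi(\sigma)\gamma$. Then $c(\sigma)\cdot\sigma c(\gamma)=c(\gamma')\cdot\gamma'c(\sigma)$, and taking components of slope $\lambda$ gives
\[
\sigma z(\gamma)-z(\gamma')=(\gamma'-1)c(\sigma)_\lambda.
\]
For $a\in\N^d$, the map $\theta$ kills the coefficient of $t^a$ on the right. Moreover $\gamma\mapsto\theta(z_a(\gamma))$ is a continuous homomorphism. So $\sigma$ acts on $\theta(z_a(\gamma))$ by $\chi(\sigma)$. Since $C(-1)^{\Gamma_K}=0$ by \cite{Tate}, the claim follows.

In case (a), the map $\theta$ extends to $\sB_1\to C\langle(t/p^r)^{1/p^\infty}\rangle$ for $r\geqslant1$. For large $r$, the base change of $\sM$ to this ring has a $\Gamma$-invariant basis. So there is an invertible matrix $g$ over it with $\theta(c(\gamma))\gamma(g)=g$. Multiplying on the right by a constant matrix, we may assume that $g(0)=1$. After enlarging $r$, we may assume that $\|g-1\|<1$ in a basis of $D$ adapted to the slopes.

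Let $\mathfrak{p}$ be the nilpotent algebra of matrices involving only slopes $\leqslant\lambda$, and let $\pr_\mathfrak{p}$ be the projection onto it. There is a unique $u\in1+\mathfrak{p}$ with $\pr_\mathfrak{p}(ug)=0$, because the linear operator $Y\mapsto Y+\pr_\mathfrak{p}(Y(g-1))$ is invertible on $\mathfrak{p}$. The element $\gamma(u)\theta(c(\gamma))^{-1}$ has the same property, so $\gamma(u)=u\,\theta(c(\gamma))$. Hence $\theta(z(\gamma))=(\gamma-1)u_\lambda$, whose coefficients with $a\in\N^d$ vanish. This proves the claim.

Now let $a\neq0$ in $\N[1/p]^d$, and choose $i$ for which $l=\mathrm{ord}_p(a_i)$ is minimal. For $j\geqslant-l$ we have $p^ja\in\N^d$, and so $\theta(\varphi^jz_a(\gamma_i))=0$ by the claim. By (B4), $z_a(\gamma_i)$ is divisible by $\varphi^l(\mu)$, which is a unit multiple of $q^{a_i}-1$. Set
\[
y_a=z_a(\gamma_i)/(q^{a_i}-1)\in\fe_\lambda\otimes B^+.
\]
By \eqref{eq:cocycle} we have $z_a(\gamma)=(q^{\langle a,\gamma\rangle}-1)y_a$ for every $\gamma$. This characterizes $y_a$, and so $y_{pa}=\varphi(y_a)$. As $p^l\leqslant|a|$ whenever $l\geqslant0$, \eqref{eq:mu} gives
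\[
v_s(y_a)+s|a|\geqslant\Big(v_{s/2}(z_a(\gamma_i))+\tfrac{s}{2}|a|\Big)+\Big(\tfrac{s}{2}|a|-\max(\log_p|a|,0)-v_s(\mu)\Big).
\]
The first term tends to infinity and the second is bounded below. Thus $y=\sum_{a\neq0}y_at^a$ lies in $(\fe_\lambda\otimes\sB)^{\varphi=1}$, and $z(\gamma)=\gamma(y)-y$.
\end{proof}

\subsection{Boundedness of the crystalline traces}\label{ss:bounded}
Fix a $\Gamma$-equivariant $\iota$ and a basis $e_1,\dots,e_n$ of $\sM$. Let $F$, $b$ and $X$ be as in \eqref{eq:X}. Define the \emph{crystalline traces} on $\sM\otimes\sB_1=\sB_1^n$ by
\[
\varrho_\alpha(y)=X\pr_\alpha(X^{-1}y).
\]
The substitution \eqref{eq:twist} changes neither $\varrho_\alpha$ nor $\pi_\alpha$. So we assume from now on that $F$ and $\txi^hF^{-1}$ have entries in $\sA$, with $h\geqslant 1$.

For $m\geqslant1$ set $s=p^{-m}$ and $\txi_m=\prod_{l=1}^m\varphi^l(\xi)$. Then
\begin{equation}\label{eq:spread}
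X=F_m\,\varphi^m(X)\,b_m^{-1},\qquad\varphi^m(X)\in\GL_n(\sB_s),\qquad\txi_m^hF_m^{-1}\in\Mat_n(\sA).
\end{equation}
In particular $X$ and $\txi_m^hX^{-1}$ have entries in $\sB_s$. Thus $\varrho_\alpha$ is defined over $\sB_s$, up to possible poles along the divisors of $\varphi^l(\xi)$. The next lemma excludes these poles.

\begin{lem}\label{lem:poles}
Let $\eta=\varphi^l(\xi)$ with $1\leqslant l\leqslant m$. The kernel of $X$ on $(\sB_s/\eta^h)^n$ is stable under every $\pr_\alpha$.
\end{lem}

\begin{proof}
Give $Q=B_s/\eta^h$ the quotient valuation $v_Q$. For $\rho\in(s,\infty)^d$, let $Q_\rho$ be the ring of series $\sum_{a\in\Z[1/p]^d}f_at^a$ with $f_a\in Q$ and $v_Q(f_a)+\langle a,\rho\rangle\to\infty$. It contains $\sB_s/\eta^h$, and $C_\rho=Q_\rho/\eta$ is the analogous ring of series over $C$. It suffices to prove, for one $\rho$, that the kernel $Z$ of $X$ on $Q_\rho^n$ is stable under $\pr_0$. Indeed, on $Q_\rho$ we have $\pr_\alpha=t^a\pr_0t^{-a}$ for $a\in\alpha$. Since $\iota$ is equivariant, $\gamma(X)$ lies in $\GL_n(\sA)X$, and so $Z$ is $\Gamma$-stable.

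We first choose $\rho$. A non-zero element of the domain $\sB_s/\eta$ has a single dominant monomial for $\rho$ outside a countable union of hyperplanes, and it is then a unit in $C_\rho$. So we may arrange for any finite set of non-zero elements to become units.

The localization of $\sB_s/\eta^h$ at $(\eta)$ is a local ring with principal nilpotent maximal ideal. Over it we can write $X=U\,\mathrm{diag}(\eta^{n_i})\,V$ with $U$ and $V$ invertible. We choose $\rho$ so that this holds over $Q_\rho$. The graded pieces of $Z$ for the filtration by the $Z\cap\eta^jQ_\rho^n$ are then $\Gamma$-stable direct summands of $C_\rho^n$, each spanned by some columns of $V^{-1}$. We also arrange that one maximal minor of each such set of columns is a unit. Each graded piece then has a unique basis for which the corresponding square submatrix is the identity. By uniqueness this basis is $\Gamma$-invariant. So $Z$ is a successive extension of copies of $C_\rho$, with the standard $\Gamma$-action.

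Now let $\delta_i=\gamma_i^{p^l}-1$. It multiplies $t^a$ by $q^{p^la_i}-1$, whose image in $\Ainf/\eta=\cO_C$ is $\theta(q^{a_i})-1$. This image is zero if $a_i\in\Z$, and divides $p$ otherwise. In the latter case $q^{p^la_i}-1$ divides $p^h$ in $\Ainf/\eta^h$. So on both $Q_\rho$ and $C_\rho$, the operator $\delta_i$ is nilpotent on the series supported on $a_i\in\Z$, and bijective on those supported on $a_i\notin\Z$.

Such Fitting decompositions are functorial, and their existence is stable under extensions of $\Z[\delta_i]$-modules. Hence $Z$ has one, and it is induced by that of $Q_\rho^n$. In other words, $Z$ is stable under projection to the monomials with $a_i\in\Z$. The product of these projections over all $i$ is $\pr_0$.
\end{proof}

\begin{prop}\label{prop:bounded}
There is an integer $c\geqslant0$ such that $\varrho_\alpha(\sM)\subseteq p^{-c}\sM$ for all $\alpha$.
\end{prop}

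\begin{proof}
Let $y\in\sA^n$, and set $y'=\txi_m^hX^{-1}y\in\sB_s^n$. Then $Xy'$ is divisible by $\txi_m^h$. The elements $\varphi^l(\xi)$ are pairwise comaximal in $\Ainf[1/p]$, so Lemma \ref{lem:poles} shows that $X\pr_\alpha(y')$ is also divisible by $\txi_m^h$. Thus $\varrho_\alpha(y)\in\sB_s^n$. By \eqref{eq:spread},
\[
\txi_m^h\,\varrho_\alpha(y)=F_m\,\varphi^m(X)\,\pr_\alpha\big(\varphi^m(X^{-1})\,\txi_m^hF_m^{-1}y\big).
\]
We have $v_s(\varphi^m(X^{\pm1}))=v_1(X^{\pm1})$ and $v_s(\txi_m)=\sum_{l=1}^mp^{l-m}\leqslant2$. Therefore
\[
v_s(\varrho_\alpha(y))\geqslant v_1(X)+v_1(X^{-1})-2h.
\]
This bound is independent of $m$, $\alpha$ and $y$, and we conclude by \eqref{eq:bounded}.
\end{proof}

\subsection{Comparison with the \'etale traces}
The \'etale traces extend to $\sM^\et=N^\et\otimes_{A^\et}\sA^\et$ by the same formula $\pi_\alpha=1\otimes\pr_\alpha$.

\begin{prop}\label{prop:compare}
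We have $\pi_\alpha=\varrho_\alpha$ as maps $\sM\to\sM^\et[1/p]$.
\end{prop}

\begin{proof}
Set $\Delta_\alpha=p^c(\pi_\alpha-\varrho_\alpha)\colon\sM\to\sM^\et$. We show that it vanishes modulo $p^j$ for each $j$.

For $f\in W_j(C^\flat)$, let $w(f)$ be the supremum of those $r\in\Z[1/p]$ with $f\in[p^\flat]^rW_j(\cO_C^\flat)$. On $\sA^\et/p^j$ set $w(\sum f_at^a)=\inf_a(w(f_a)+|a|)$, and extend $w$ to $\sM^\et/p^j$ using the basis $(e_i)$. Then $w(fg)\geqslant w(f)+w(g)$ and $w(\varphi f)=p\,w(f)$. Moreover $w\geqslant0$ on $\sA/p^j$, and only $0$ has infinite valuation. Since $F$ has entries in $\sA$, we have $w(\varphi_My)\geqslant p\,w(y)$.

Let $y\in\sM$. Both $\sum_\beta\pi_\beta(y)$ and $\sum_\beta p^c\varrho_\beta(y)$ converge for $w$, to $y$ and $p^cy$ respectively. For the second sum, this is because it converges for $v_1$ and its terms lie in $\sM$. Hence
\begin{equation}\label{eq:sumzero}
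w(\Delta_\beta y)\to\infty\qquad\text{and}\qquad\sum_\beta\Delta_\beta y=0.
\end{equation}
For either family of traces, $\varphi_M$ takes elements of degree $\beta$ to elements of degree $p\beta$. So for $f\in\sA$ and $m\geqslant0$ we have
\begin{equation}\label{eq:recursion}
\Delta_\alpha\big(f\varphi_M^m(y)\big)=\sum_{\beta'}\pr_{\alpha-\beta'}(f)\;\varphi_M^m\Big(\sum_{p^m\beta=\beta'}\Delta_\beta y\Big).
\end{equation}

Choose $r\geqslant0$ with $w(\txi^{-h})\geqslant-r$, so that $w(\txi_m^{-h})\geqslant-rp^m$. Take $y$ to be a basis vector. For $m$ large, \eqref{eq:sumzero} shows that every inner sum in \eqref{eq:recursion} has $w\geqslant r+1$. Indeed, the sum for $\beta'=0$ tends to zero, and the other sums involve only indices $\beta$ outside a large finite set.

Each $\txi_m^he_i$ is an $\sA$-linear combination of $\varphi_M^m(e_1),\dots,\varphi_M^m(e_n)$. So for large $m$,
\[
w(\Delta_\alpha e_i)\geqslant(r+1)p^m-rp^m=p^m.
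\]
Thus $\Delta_\alpha e_i=0$ modulo $p^j$ for all $\alpha$ and $i$. The case $m=0$ of \eqref{eq:recursion} now gives $\Delta_\alpha=0$ modulo $p^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Propositions \ref{prop:bounded} and \ref{prop:compare}, we have $\pi_\alpha(\sM)\subseteq\sM[1/p]\cap\sM^\et=\sM$. For $y\in\sM$, the equivariance of $\iota$ gives
\[
(\gamma-1)\pi_0(y)=X\cdot(\gamma-1)\pr_0(X^{-1}y)\in\sA^n\cap\mu\sB_1^n.
\]
By (B4), applied to each coefficient, this intersection is $\mu\sA^n$. So \eqref{eq:star} holds for $\sM$.

As $R_\kappa$ injects into $\kappa[[t]]$, the ring $R/p$ injects into $(\cO_C/p)[[t]]$. Thus $R_\infty^\flat\to\sA/p$ is injective modulo $p^\flat$. By (I), condition \eqref{eq:star} holds for $M$, and we conclude by Lemma \ref{lem:criterion}.
\end{proof}

\section{Shtukas on smooth formal schemes}\label{s:global}

In this section we deduce the two classification theorems, and give examples showing that their hypotheses cannot be dropped.

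\subsection{The classification over $\cO_C$}

\begin{thm}\label{thm:geom}
Let $\X$ be a connected smooth formal $\cO_C$-scheme. Then $T_\sht$ is fully faithful and reflects exactness. If $\cP$ is in its essential image, then $\cP_\dR$ is analytic. Conversely, $\cP$ is in its essential image in each of the following cases:
\begin{enumerate}
\item[(a)] $\cP_\dR$ is analytic on a non-empty open subset of $\X_\eta$;
\item[(b)] $\X$ is a component of $\X'_{\cO_C}$, with $\X'$ smooth over $\cO_K$, and $\cP$ is pulled back from $\X'$;
\item[(c)] $\cP$ is isoclinic at a closed point of the special fiber.
\end{enumerate}
\end{thm}

\begin{proof}
Exactness was treated in \S\ref{ss:perf}. Full faithfulness is Zariski local, and holds on toric charts by Theorem \ref{thm:MT} and Proposition \ref{prop:descent}. It follows that lying in the essential image is a local condition. If $M=N\otimes_AA_\infty$ is small on a toric chart, then $\cP_\dR$ comes there from the $R[1/p]$-module $(N/\xi)[1/p]$.

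For the converse, choose an $\cO_C$-point $x$, and a chart whose coordinates vanish at $x$, satisfying the corresponding hypothesis of Theorem \ref{thm:local}. In case (b) we first replace $K$ by the completion of its maximal unramified extension. Then $\cP$ is small on this chart. So $\cP$ is prismatic on the non-empty open subset $\mathfrak{U}$ of the chart where $t_1\cdots t_d$ is invertible.

Now let $\Spf(R)\subseteq\X$ be any toric chart. It meets $\mathfrak{U}$, since $\X_\kappa$ is irreducible. On a non-empty affine open subset of the intersection $\cP$ is prismatic, and hence small for the coordinates of $R$. By Corollary \ref{cor:open} it is small on $R$, and hence prismatic on $R$.
\end{proof}

\subsection{The classification over $\cO_K$}

\begin{defn}
Let $\X$ be smooth over $\cO_K$. The category $\Vect^\varphi((\X_{\cO_C})_{\Prism})^{\Gamma_K,\mathrm{ur}}$ consists of the prismatic $F$-crystals $\cE$ on $\X_{\cO_C}$ with a semilinear $\Gamma_K$-action which is
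\begin{itemize}
\item \emph{continuous}, meaning that the action on $\cE(A_\infty)$ is continuous for each toric chart of $\X$;
\item \emph{unramified}, meaning that $I_K$ acts trivially on the $F$-crystal $\cE|_{\X_{\overline{k}}}$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:arith}
For $\X$ smooth over $\cO_K$ there is a bi-exact $\otimes$-equivalence
\[
\Sht(\X)\isomto\Vect^\varphi\big((\X_{\cO_C})_{\Prism}\big)^{\Gamma_K,\mathrm{ur}},\qquad\cP\mapsto\cE_\cP,
\]
characterized by a natural $\Gamma_K$-equivariant isomorphism $T_\sht(\cE_\cP)\simeq\cP|_{\X_{\cO_C}}$.
\end{thm}

\begin{proof}
Theorem \ref{thm:geom}, applied to each component of $\X_{\cO_C}$, gives $\cE_\cP$. It also gives the $\Gamma_K$-action, by full faithfulness. On a toric chart we have $\cE_\cP(A_\infty)=\cP(R_\infty)$. An automorphism of a locally free crystal on a smooth scheme is determined by its pullback to the perfection. So Proposition \ref{prop:descent} shows that the action is continuous and unramified.

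To prove that the functor is an equivalence, we may work on a toric chart $R$. By Theorem \ref{thm:MT}, the target is the full subcategory of small objects in the category described in Proposition \ref{prop:descent}. That category is equivalent to $\Sht(\Spf(R))$, and we have just shown that all of its objects are small. On both sides exactness is detected on $A_\infty$.
\end{proof}

\begin{cor}\label{cor:real}
A shtuka $\cP$ on a smooth formal $\cO_K$-scheme $\X$ functorially determines:
\begin{enumerate}
\item a locally free $F$-crystal on $\X_k$ whose pullback to the perfection is the special fiber of $\cP$;
\item a vector bundle with integrable connection on $\X_{\cO_C}$ whose associated $v$-bundle is $\cP_\dR|_{\X_{\eta,C}}$;
\item a complex of sheaves of $\Ainf$-modules on $\X_{\cO_C}$ with Frobenius, whose crystalline, de Rham and \'etale specializations compute the geometric cohomology of \textup{(1)}, \textup{(2)} and $T_\et(\cP)$.
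\end{enumerate}
\end{cor}

\begin{proof}
Apply to $\cE_\cP$ the specialization functors and comparison theorems of \cite[\S\S5--6]{MT}. These give everything, except that the $F$-crystal is obtained on $\X_{\overline{k}}$. It carries a continuous semilinear action of $\Gamma_K/I_K$, and so descends to $\X_k$ by Galois descent modulo each power of $p$.
\end{proof}

\subsection{Examples}
Let $K$ be finite over $\Q_p$, and let $H$ be a connected $p$-divisible group over $\cO_K$. Let $M_H\in\BKF(\cO_C)$ be the covariant Dieudonn\'e module of $H_{\cO_C}$, normalized so that $\Q_p/\Z_p$ gives the unit object $\mathbf{1}$ (see \cite[Theorem 14.4.1]{SW} and \cite{ALB}). Then $T_pH=\Hom(\mathbf{1},M_H)$. All these homomorphisms vanish over $W(\overline{k})$, because $H$ is connected.

\begin{example}\label{ex:arith}
Twist the $\Gamma_K$-action on $M_H\oplus\mathbf{1}$ by a continuous cocycle with values in $T_pH$. By Proposition \ref{prop:descent}, the result is a shtuka on $\Spf(\cO_K)$. Thus \emph{every} extension of $\Z_p$ by $T_pH$ comes from a shtuka.

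For $H=\mu_{p^\infty}$ this includes the Tate modules of Tate curves, which are not crystalline. Now let $H$ come from an elliptic curve with supersingular reduction. Then $H^1(K,V_pH)$ has dimension $2[K:\Q_p]$, while the subspace $H^1_g$ of de Rham extensions has dimension $[K:\Q_p]$ (see \cite[\S3]{BK}). So there are shtukas on $\Spf(\Z_p)$ which are not de Rham.
\end{example}

\begin{example}\label{ex:geom}
Let $H$ have height $2$ and dimension $1$, and let $R=\cO_C\langle t^{\pm1}\rangle$. The lattice $T_pH\otimes\BdR^+$ has colength $1$ in $M_H\otimes\BdR^+$, so some $e\in T_pH$ is non-zero in $(M_H/\xi)[1/p]$. Twist the $\Gamma$-action on $(M_H\oplus\mathbf{1})\otimes A_\infty$ by the homomorphism $\gamma\mapsto\gamma e$. By Proposition \ref{prop:descent}, this defines a shtuka $\cP$ on $\Spf(R)$.

The group $\Gamma$ acts on a basis of $(\cP(R_\infty)/\xi)[1/p]$ through non-trivial constant unipotent matrices. So the invariants do not generate this module, and $\cP$ is not prismatic.
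\end{example}

\section{De Rham shtukas and log prismatic $F$-crystals}\label{s:dR}

In this last section we determine which shtukas are prismatic, or log prismatic, over $\cO_K$ itself.

\subsection{Shtukas over $\cO_K$}

\begin{prop}[{cf.\ \cite{Du}}]\label{prop:point}
The \'etale realization on $\Sht(\Spf(\cO_K))$ is fully faithful. If $T_\et(\cP)$ is de Rham, then it is semistable. If the isocrystal $D$ of $\cP$ is isoclinic, then $T_\et(\cP)$ is crystalline.
\end{prop}

\begin{proof}
Set $M=\cP(\cO_C)$ and $T=T_\et(\cP)$. We have $M[1/\mu]=T\otimes\Ainf[1/\mu]$. By Fargues' theorem, the functor sending $M$ to the pair $(T,\Xi)$, where $\Xi=M\otimes\BdR^+$, is fully faithful (see \cite[Lemma 4.26 and Theorem 4.28]{BMS}).

Apply Lemmas \ref{lem:rigid} and \ref{lem:aut} with $d=0$. They identify $M\otimes B_1$ with $D\otimes B_1$, with $I_K$ acting through a cocycle valued in $\cU$. So $\Xi$ is \emph{unipotent}, meaning that as a representation of $I_K$ it is a successive extension of copies of $\BdR^+$.

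If $\Xi$ and $\Xi'$ are unipotent, then any equivariant $\BdR$-linear map $\Xi[1/\xi]\to\Xi'[1/\xi]$ takes $\Xi$ into $\Xi'$. Indeed, $C(-j)^{I_K}=0$ for $j\geqslant1$, so there is no non-zero equivariant linear map $\Xi\to\xi^{-j}\Xi'/\xi^{1-j}\Xi'$. Together with Proposition \ref{prop:descent}, this proves full faithfulness. It also shows that $\Xi=D_\dR(T)\otimes_K\BdR^+$ when $T$ is de Rham.

For the remaining claims we may assume that $k$ is algebraically closed. Suppose that $T$ is de Rham. By the $p$-adic monodromy theorem \cite{Ber}, it is potentially semistable. Let $D'$ be its $(\varphi,N,\Gamma_K)$-module, and set $\Bmax=B_1[1/\log q]$. Taking the kernel of $N$ in the semistable comparison isomorphism identifies $T\otimes\Bmax$ with $D'\otimes\Bmax$. Under this identification $\Xi$ corresponds to $D'\otimes\BdR^+$. An element $\sigma\in\Gamma_K$ acts by $\exp(n_\sigma\log(q)N)\circ(\sigma\otimes\sigma)$, for some $n_\sigma\in\Z_p$.

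We thus obtain a $(\varphi,\Gamma_K)$-equivariant isomorphism
\[
f\colon D\otimes\Bmax\isomto D'\otimes\Bmax
\]
which matches the $\BdR^+$-lattices. Write $f=\log(q)^{-j}f'$, with $f'$ defined over $B_1$ and $j\geqslant0$ minimal. As $\varphi(f')=p^jf'$, the map $f'$ is defined over $B^+$. If $j>0$ then $\theta(f')=0$, and so $\theta(\varphi^if')=0$ for all $i\geqslant0$. By (B4), $f'$ is then divisible over $B_1$ by $\log q=\mu\omega$, contradicting minimality.

So $f$ is defined over $B_1$, and likewise so is $f^{-1}$. Applying $\red$, which kills $\log q$, gives an equivariant isomorphism $D\simeq D'$. Hence $\Gamma_K$ acts trivially on $D'$, which means that $T$ is semistable.

Finally, if $D$ is isoclinic then $\cU=1$, so $\Xi$ has an invariant basis and $T$ is de Rham. Then $D'\simeq D$ is isoclinic, which forces $N=0$.
\end{proof}

\subsection{Full faithfulness of the \'etale realization}
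Let $\X$ be semistable over $\cO_K$. \'Etale locally it has the form $\Spf(R)$, with $R$ \'etale over
\[
\cO_K\langle t_1,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}\rangle/(t_1\cdots t_r-\varpi).
\]
Let $(\fS,(E))$ be the associated Breuil--Kisin log prism (see \cite[\S2]{DLMS2}), and set $u=t_1\cdots t_r\in\fS$. The rings $\fS$ and $\fS/p$ are regular, and $\fS/(p,u)=R/\varpi$.

The perfection of $\fS$ is $W(\sR)$, where $\sR$ is the $u$-completed perfection of $\fS/p$, and it is faithfully flat over $\fS$. The perfectoid ring $S=W(\sR)/E$ is obtained from $R$ by adjoining the $p$-power roots of the $t_i$ and completing. It is $p$-torsion-free, it gives a $v$-cover of $\Spd(R)$, and $\overline{S}=(R/\varpi)_{\mathrm{perf}}$.

\begin{prop}\label{prop:ff}
The functor $T_\et\colon\Sht(\X)\to\Loc_{\Z_p}(\X_\eta)$ is fully faithful.
\end{prop}

\begin{proof}
We may assume that $\X=\Spf(R)$ as above. A map $T_\et(\cP)\to T_\et(\cP')$ gives a $\varphi$-equivariant map
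\[
f\colon\cP(S)\otimes W(\sR[1/u])\to\cP'(S)\otimes W(\sR[1/u]).
\]
By Proposition \ref{prop:point}, $f$ is integral at every point $S\to\cO_C$ lying over a classical point of $\X_\eta$. Such points are dense in $|\Spa(S[1/p])|=|\Spa(\sR[1/u])|$, because this space is a limit of finite \'etale covers of $\X_\eta$.

Let $g\in\sR[1/u]$ be a Teichm\"uller coefficient of a matrix coefficient of $f$. The open sets $\{|g|^{p^j}\geqslant|u|^{-1}\}$ contain none of these points, and so are empty. Thus $g$ is power-bounded. Up to an element of $\sR$, it lies in $(\fS/p)^{1/p^j}[1/u]$ for some $j$. As $(\fS/p)^{1/p^j}$ is Noetherian and normal, we get $g\in\sR$. Hence $f(\cP(S))\subseteq\cP'(S)$.

It remains to descend $f$. Let $S_1$ be the perfectoidization of $S\widehat{\otimes}_RS$. The multiplication map $S_1\to S$ induces an isomorphism $\overline{S}_1\simeq\overline{S}$, so $S_1$ is $p$-torsion-free by (P1). The \'etale realization is therefore faithful on $\BKF(S_1)$, as it is on $\BKF(S)$. So $f$ respects the descent data, and is the unique morphism with the given realization.
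\end{proof}

\subsection{The essential image of the shtuka realization functor}
By \cite[Proposition 2.18]{MW}, forgetting log structures identifies the perfect log prismatic site of $(\X,M_\X)$ with the perfect prismatic site of $\X$. So restriction to perfect prisms defines a functor
\[
T_\sht\colon\Vect^\varphi((\X,M_\X)_{\Prism})\to\Sht(\X),
\]
compatible with \'etale realization. We use the following results on a $\Z_p$-local system $\mathbb{L}$ on $\X_\eta$, with $\X$ connected.
\begin{enumerate}
\item[(L1)] If $\mathbb{L}$ is de Rham at one classical point, then it is de Rham at all of them \cite{LZ}.
\item[(L2)] If $\mathbb{L}$ is semistable at all classical points, then it is semistable \cite[Theorem 1.1]{GY}.
\item[(L3)] If $\X$ is smooth, a semistable $\mathbb{L}$ has an associated $F$-isocrystal with a horizontal nilpotent endomorphism $N$. This specializes to the monodromy operator at each classical point, and $\mathbb{L}$ is crystalline if and only if $N=0$ \cite[Theorem 1.10]{GY}.
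\item[(L4)] The \'etale realization identifies analytic log prismatic $F$-crystals with semistable local systems \cite{DLMS2}. For $\X$ smooth, it identifies analytic prismatic $F$-crystals with crystalline local systems \cite{GR}, \cite{DLMS1}. In both cases the locally free $F$-crystals form a full subcategory.
\end{enumerate}

\begin{thm}\label{thm:dR}
Let $\X$ be connected and semistable over $\cO_K$. Then $T_\sht$ is a bi-exact $\otimes$-equivalence from $\Vect^\varphi((\X,M_\X)_{\Prism})$ to the category of shtukas $\cP$ for which $T_\et(\cP)$ is de Rham at one classical point. If $\X$ is smooth, the same holds for $\Vect^\varphi(\X_{\Prism})$, with crystalline in place of de Rham.
\end{thm}

\begin{proof}
By (L4) and Proposition \ref{prop:ff}, the functor $T_\sht$ is fully faithful and lands in the stated subcategory. It reflects exactness because $\fS\to W(\sR)$ is faithfully flat and $\fS$ covers the final object. It remains to prove essential surjectivity.

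Suppose that $\mathbb{L}=T_\et(\cP)$ is de Rham at one point. By (L1), Proposition \ref{prop:point} and (L2), it is semistable. So $\mathbb{L}=T_\et(\cV)$ for an analytic log prismatic $F$-crystal $\cV$. If $\X$ is smooth and $\mathbb{L}$ is crystalline at one point, then the horizontal operator $N$ of (L3) vanishes at a point, and hence everywhere. In this case we take $\cV$ to be an analytic prismatic $F$-crystal. By Proposition \ref{prop:ff}, it suffices in both cases to show that $\cV$ is locally free.

We work on $\Spf(R)$ as above. Let $\fM$ be the module of sections of $\cV$ on $\Spec(\fS)-V(p,E)$, a finite reflexive $\fS$-module. It is enough to prove that $\fM$ is projective. Indeed, the self-products of $\fS$ are flat over $\fS$, so $(p,E)$ is a regular sequence in them and the descent datum extends across $V(p,E)$, as in \cite[Proposition 1.26]{IKY}.

As $\fS$ is regular, $\fM$ is locally free in codimension $2$, and in particular at the generic points of $V(p,E)$. So $\cV$ is locally free on a dense principal open subset $\Spf(R')\subseteq\Spf(R)$. On this subset $T_\sht(\cV)\simeq\cP$ by Proposition \ref{prop:ff}. Set $M=\cP(S)$, and let $\sR'$ be the analogue of $\sR$ for $R'$. The identification of \'etale $\varphi$-modules
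\[
f\colon\fM\otimes_\fS W(\sR[1/u])\isomto M\otimes_{W(\sR)}W(\sR[1/u])
\]
and its inverse therefore become integral over $W(\sR')$.

The ring $\sR/u$ is flat over the reduced ring $R/\varpi$, so it injects into $\sR'/u$. As in (I), it follows that $\langle f(y),\ell\rangle$ lies in $W(\sR)$ for $y\in\fM$ and $\ell\in M^\vee$. Likewise $\langle f^{-1}(y),\ell\rangle$ lies in $W(\sR)$ for $y\in M$ and $\ell\in\fM^\vee$. By flatness and reflexivity,
\[
\fM\otimes_\fS W(\sR)=\Hom_\fS(\fM^\vee,W(\sR)).
\]
So $f$ restricts to an isomorphism $\fM\otimes_\fS W(\sR)\isomto M$. As $M$ is projective, so is $\fM$, by faithfully flat descent.
\end{proof}

\begin{cor}\label{cor:pgr}
Let $\X$ be smooth over $\cO_K$. A crystalline $\Z_p$-local system on $\X_\eta$ has prismatically good reduction if and only if it is the \'etale realization of a shtuka on $\X$.
\end{cor}

\subsection{$\cG$-shtukas}
Let $\cG$ be a smooth affine group $\Z_p$-scheme with connected fibers. A $\cG$-object in an exact $\otimes$-category is an exact $\otimes$-functor to it from $\mathbf{Rep}_{\Z_p}(\cG)$, and the $\cG$-objects in $\Sht(\X)$ are the $\cG$-shtukas (see \cite[\S3.1]{IKY}).

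\begin{cor}\label{cor:G}
The equivalences of Theorems \ref{thm:geom}, \ref{thm:arith} and \ref{thm:dR} induce equivalences on $\cG$-objects. Suppose moreover that $\cG_{\Q_p}$ is reductive, and that $\X$ is connected and smooth over $\cO_K$ or $\cO_C$. Then a $\cG$-shtuka on $\X$ which is basic at one closed point is the realization of a unique $\cG$-object in $\Vect^\varphi(\X_{\Prism})$.
\end{cor}

\begin{proof}
The first claim follows from bi-exactness. For the second, write $\cP_\Lambda$ for the shtuka attached to a representation $\Lambda$. It suffices to show that each $\cP_\Lambda$ is prismatic.

The Newton cocharacter at the given point is central and defined over $\Q_p$. So $\cP_\Lambda$ is isoclinic there whenever $\Lambda[1/p]$ is irreducible. In general $\Lambda[1/p]$ is semisimple, and $\cP_\Lambda$ is isogenous to a direct sum of such shtukas.

Over $\cO_C$, it follows from Theorem \ref{thm:geom} that $(\cP_\Lambda)_\dR$ is analytic, and then that $\cP_\Lambda$ is prismatic. Over $\cO_K$, Proposition \ref{prop:point} shows that $T_\et(\cP_\Lambda)$ is crystalline at any classical point specializing to the given one, and Theorem \ref{thm:dR} applies.
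\end{proof}

\end{document}
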